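\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\bE}{\mathbf E}
\newcommand{\elem}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\AG}{AG}
\DeclareMathOperator{\DG}{DG}
\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\cl}{cl}

\title[Quadratic classes]{The extremal function of a quadratic class of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A minor-closed class of matroids is quadratic if its largest simple rank-$n$ members have $\Theta(n^2)$ elements. We prove that, in every such class, this maximum is a polynomial in $n$ for large $n$, as conjectured by Geelen, Gerards, and Whittle. Over a finite field, the extremal matroids are spanned by lifts of Dowling geometries. We deduce the extremal functions for excluding projective and affine geometries over prime fields, which Nelson and Walsh obtained subject to the matroid minors hypothesis. Our proofs do not use that hypothesis.
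\end{abstract}

\maketitle

\section{Introduction}

Nelson and Walsh \cite{nw} identified the densest matroids of large rank over a prime field that omit a given projective or affine geometry as a minor. Their theorems assume the matroid minors hypothesis of Geelen, Gerards, and Whittle \cite{ggw}, as corrected by Grace and van Zwam \cite{gvz2}. To our knowledge no proof of this hypothesis has appeared. We remove the assumption. The simplest case is the following.

\begin{theorem}\label{binary}
Let $t\ge 0$. Every simple binary matroid of sufficiently large rank $n$ with no $\PG(t+2,2)$-minor has at most $2^t\binom{n-t+1}{2}+2^t-1$ elements.
\end{theorem}

This comes from a result that requires no representability at all. The \emph{extremal function} $h_{\cM}(n)$ of a class $\cM$ is the largest size of a simple member of $\cM$ with rank at most $n$. A simple $M\in\cM$ is \emph{extremal} if $|M|=h_{\cM}(r(M))$. Minor-closed classes are taken to be nonempty and closed under isomorphism. Their extremal functions are governed by the growth rate theorem \cite{gkw}.

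\begin{theorem}\label{grt}
If a minor-closed class $\cM$ omits some simple rank-$2$ matroid, then there is a constant $\alpha$ such that either
\begin{itemize}
\item $h_{\cM}(n)\le\alpha n$ for all $n$,
\item $\binom{n+1}{2}\le h_{\cM}(n)\le\alpha n^2$ for all $n$, or
\item $\cM$ contains all $\GF(q)$-representable matroids for some $q$.
\end{itemize}
\end{theorem}

A class satisfying the second outcome is \emph{quadratic}. Our main result proves Conjecture 7.4 of \cite{ggw}. Its last part addresses the next conjecture there, that lifts of frame matroids account for the leading coefficient.

\begin{theorem}\label{main}
For every quadratic minor-closed class $\cM$ there are integers $g\ge1$, $b$ and $c$ such that
\[h_{\cM}(n)=g\tbinom n2+bn+c\]
for all sufficiently large $n$. Moreover,
\begin{enumerate}[(1)]
\item every extremal matroid of sufficiently large rank $n$ has an $M(K_{n+1})$-restriction, and
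\item there is an integer $t$ such that, for every $m$, some simple member of $\cM$ has a basis $T\cup V$ with $|T|=t$ and $|V|=m$ as follows: each element is spanned by $T$ and at most two elements of $V$, and for all distinct $u,v\in V$, exactly $g$ elements are spanned by $T\cup\{u,v\}$ but by neither $T\cup\{u\}$ nor $T\cup\{v\}$.
\end{enumerate}
\end{theorem}

More can be said over a finite field $\bF=\GF(q)$. Let $\Gamma\le\bF^*$, and let $\Lambda$ be an additive subgroup of $\bF^t$ that spans $\bF^t$ and is closed under scaling by $\Gamma$. Write $b_1,\dots,b_{n-t}$ for the unit vectors of $\bF^{n-t}$. Let $\DG(n,\Gamma,\Lambda)$ be the simple matroid whose points are spanned by the nonzero vectors
\[\lambda,\qquad b_i+\lambda,\qquad b_i-\gamma b_j+\lambda\qquad(i\ne j,\ \gamma\in\Gamma,\ \lambda\in\Lambda)\]
of $\bF^t\oplus\bF^{n-t}$. As in \cite{nw}, we write $\DG(n,\Gamma)^t$ when $\Lambda=\bF^t$. This matroid has size
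\[f_{q,|\Gamma|,t}(n)=q^t\left(|\Gamma|\tbinom{n-t}{2}+n-t\right)+\tfrac{q^t-1}{q-1}.\]

\begin{theorem}\label{field}
Let $\cM$ be a quadratic minor-closed class of matroids representable over a finite field $\bF$, and let $g$ be as in Theorem~\ref{main}. Up to row operations and column scalings, every $\bF$-representation of an extremal matroid of sufficiently large rank $n$ contains the points of $\DG(n,\Gamma,\Lambda)$, for some $\Gamma$ and $\Lambda$ with $|\Gamma||\Lambda|=g$.
\end{theorem}

If $q$ is prime, then $\Lambda=\bF^t$, and $g$ determines $\Gamma$ and $t$. So for large $n$ every extremal matroid has $\DG(n,\Gamma)^t$ as a spanning restriction, and $h_{\cM}-f_{q,|\Gamma|,t}$ is a polynomial of degree at most one. This sharpens \cite[Theorem 1.6]{nw} and makes it unconditional. For geometries we obtain exact answers.

\begin{theorem}\label{geom}
Let $\bF=\GF(q)$ have characteristic $p$, let $t\ge0$, and suppose that one of the following holds.
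\begin{enumerate}[(a)]
\item $p=2$, $\Gamma=\bF^*$, and $N$ is $\PG(t+2,2)$ or $\AG(t+3,2)$.
\item $p=3$, $\Gamma=\bF^*$, and $N$ is $\AG(t+2,3)$.
\item $q=p\ge3$, $\Gamma$ is the group of nonzero squares, and $N$ is $\PG(t+1,p)$ or, if $p\ge5$, $\AG(t+1,p)$.
\end{enumerate}
Let $\cM$ be the class of $\bF$-representable matroids with no $N$-minor. For all sufficiently large $n$, we have $h_{\cM}(n)=f_{q,|\Gamma|,t}(n)$, and $\DG(n,\Gamma)^t$ is the only extremal matroid of rank $n$.
\end{theorem}

The cases with $q$ prime are Theorems 1.3--1.5 of \cite{nw}, now without the hypothesis. They include Theorem~\ref{binary}. For binary matroids, the case $t=0$ goes back to \cite{heller,kmpr}, and $\PG(3,2)$ was treated using templates in \cite{gvz1}.

The closest unconditional work is as follows. Geelen and Nelson \cite{gn1} characterised the classes whose extremal function is eventually $\binom{n+1}{2}$. Geelen, Nelson, and Walsh \cite{gnw} found $h_{\cM}$ up to a linear term when $\cM$ does not contain all the lift matroids over any nontrivial finite group. They found it exactly for complex-representable matroids omitting a line, where Kroeker and Lund \cite{kl} have since proved the bound in every rank. The classes in Theorem~\ref{geom} with $t\ge1$ contain all $\mathbb Z_p$-lift matroids, so these results do not cover them.

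From \cite{gn1,gnw} we take the ideas of linking a bounded set to a spanning clique and of studying elements on many long lines. Our main external tool is the spanning clique theorem of \cite{gn2}. It shows that a large extremal matroid is locally a frame matroid after a bounded contraction. The new steps are to assemble these local frames into one dense graph (Section~\ref{charts}), to show that this graph has $n+O(1)$ vertices (Section~\ref{taming}), and to solve the extremal problem using its minors (Section~\ref{density}). We work in an ultraproduct, and so obtain no explicit bound on `sufficiently large'. We do not prove the matroid minors hypothesis itself.

\section{Preliminaries}

Our notation follows Oxley \cite{oxley}. We write $\elem(M)$ for the number of points of $M$, and call a line \emph{long} if it has at least three points. The \emph{nullity} of a set $X$ is $|X|-r(X)$. When convenient, contracted elements are retained as loops.

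Until the end of Section~\ref{mainsec}, fix a quadratic class $\cM$, with $h=h_{\cM}$ and $h(n)\le\alpha n^2$. We may assume that $\cM$ is closed under adding loops and parallel elements. The class omits a line, and hence $U_{s,2s}$ for large $s$. It also omits all projective geometries of large rank. We state the results that we cite in the form they take for such a class.

\subsection*{Frames}
We will use finitary matroids, which may be infinite but have only finite circuits. A \emph{frame} of such a matroid $N$ is a basis $B$ such that each element is spanned by at most two members of $B$. The members of $B$ are \emph{vertices}. The \emph{support} $s(e)$ of an element $e$ is the least subset of $B$ spanning $e$, and $s(X)=\bigcup_{e\in X}s(e)$. An \emph{edge} is an element whose support has size two; we speak of its vertices as in a graph. Three elements are \emph{tied} if each is spanned by the other two. We use these facts freely.
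\begin{enumerate}[(F1)]
\item If $e\in\cl(X)$, then $s(e)\subseteq s(X)$. If $v\in s(e)$, then $v$ is spanned by $\{e\}\cup(s(e)-\{v\})$.
\item If $F\subseteq B$, then $N/F$ has frame $B-F$ and supports $s(e)-F$. For any finite set $X$, some subset of $B$ is a frame of $N/X$.
\item Let $e,x,y$ be tied, with $s(e)\ne\varnothing$ and $s(x)\not\subseteq s(e)$. Then $s(x)-s(e)=s(y)-s(e)=\{w\}$ for some $w$, and for each $v\in s(e)$, one of $x,y$ has support $\{v,w\}$.
\end{enumerate}
The last holds because a vertex in one of the three supports must lie in another.

A \emph{$B$-clique} is a matroid with frame $B$ in which each pair of vertices lies in a triangle. Two matroids on the same ground set are \emph{adjacent} if one of the two differences of their rank functions is nondecreasing with values in $\{0,1\}$. An elementary lift or projection of $N$ is adjacent to $N$. Adjacency survives restriction and contraction. If adjacent matroids give different ranks to $X$, then contracting any superset of $X$ makes them equal.

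\begin{theorem}[{\cite[Theorem 1.2]{gn2}}]\label{spanning}
There is an integer $D$ such that, if $M\in\cM$ has a spanning $B$-clique restriction, then there are matroids $M=N_0,N_1,\dots,N_D$, each adjacent to the next, such that $N_D$ has a frame.
\end{theorem}

We fix this $D$ throughout.

\begin{theorem}[\cite{gw}]\label{clique}
For each $k$ there is a constant $c$ such that every $M\in\cM$ with $\elem(M)>c\,r(M)$ has an $M(K_k)$-minor.
\end{theorem}

\subsection*{Connectivity}
Let $\sqcap_M(X,Y)=r(X)+r(Y)-r(X\cup Y)$ and $\lambda_M(X)=\sqcap_M(X,E(M)-X)$. We say $M$ is \emph{vertically $k$-connected} if $X$ or its complement is spanning whenever $\lambda_M(X)<k-1$. We need the form of Tutte's linking theorem due to Geelen, Gerards, and Whittle (see \cite[Theorem 2.4]{gn1}), and a lemma on lifts.

\begin{theorem}\label{tutte}
For disjoint $X,Y\subseteq E(M)$, there is a minor $M'$ of $M$ on $X\cup Y$ such that $M'|X=M|X$, $M'|Y=M|Y$, and $\lambda_{M'}(X)$ is the minimum of $\lambda_M(A)$ over $X\subseteq A\subseteq E(M)-Y$.
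\end{theorem}

\begin{lemma}[{\cite[Lemma 5.2]{gn1}}]\label{lift}
For all $m>\rho\ge0$ there is an integer $k$ such that, if $M\in\cM$, $(M/C)|K\cong M(K_{k,k})$ and $\sqcap_M(C,K)\le\rho$, then $M|K$ has an $M(K_{m,m})$-restriction.
\end{lemma}

\subsection*{Limits}
A \emph{limit} is an ultraproduct $M$ of a sequence of simple matroids $M_i\in\cM$ along a nonprincipal ultrafilter; see \cite{goldblatt} for background. A set is \emph{internal} if it is an ultraproduct of sets. Internal sets have sizes and ranks in the nonstandard integers. By {\L}o\'s's theorem, first-order facts about finite matroids and graphs hold for internal ones, and sets defined from internal data are internal.

The word \emph{finite} always has its ordinary meaning. Finite subsets of internal sets are internal. A finite restriction of a contraction of $M$ by an internal set belongs to $\cM$. An inequality between $h$ and a fixed polynomial that holds at all large finite arguments also holds at infinite ones. Constants, including those implicit in $O(\cdot)$, are ordinary real numbers.

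\section{Cliques and Projections}

We first show that bounded pieces of highly connected matroids can be placed in the span of a clique. This is a version of the tangle arguments of \cite{gn1,gnw}.

\begin{lemma}\label{link}
For each $t\ge1$ there is an integer $k$ such that, if $M\in\cM$ is vertically $(t+1)$-connected with an $M(K_k)$-minor, and $X\subseteq E(M)$ has $|X|\le t$, then $M|X$ is a restriction of a member of $\cM$ with a spanning $M(K_{t+1})$-restriction.
\end{lemma}
\begin{proof}
Let $k$ be large, let $Q=(M/C)|K\cong M(K_k)$, and let $\rho=r(X)$. By adding parallel elements, we may assume that $X$ avoids $C\cup K$. One side of any partition of $K$ spans $Q$. So for each $C_1\subseteq C$ and each set $A$,
\begin{equation}\label{round}
\lambda_{M/C_1}(A)\ge\lambda_Q(K\cap A)=\min\{r_Q(K\cap A),r_Q(K-A)\}.
\end{equation}
Call $A$ \emph{thin} if $X\subseteq A$ and $K-A$ spans $Q$. By vertical connectivity, $\lambda_M(A)\ge\rho$ for every thin $A$. Choose $C_1\subseteq C$ maximal so that the same is true in $M_1=M/C_1$. Since $X$ is thin, $M_1|X=M|X$.

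Call a thin set $A$ \emph{tight} if $\lambda_{M_1}(A)=\rho$; for example, $X$ is tight. Tight sets satisfy $r_Q(K\cap A)\le\rho$ by \eqref{round}. So the union of two tight sets is thin, and is tight by submodularity. Let $A$ be the largest tight set. For each $e\in C-C_1$, some thin set $A'$ has $\lambda_{M_1/e}(A')<\rho$, and then $A'\cup\{e\}$ is tight. Thus $C-C_1\subseteq A$.

The edges in $K\cap A$ meet at most $2\rho$ vertices of $K_k$, and $\sqcap_{M_1}(C-C_1,K-A)\le\rho$. Lemma~\ref{lift} therefore gives $R\subseteq K-A$ with $M_1|R\cong M(K_{2t+1,2t+1})$. Note that $r_Q(R)\ge4t+1-\rho\ge\rho$. If $X\subseteq A'\subseteq E(M_1)-R$, then either $A'$ is thin or $K\cap A'$ spans $Q$. In both cases $\lambda_{M_1}(A')\ge\rho$, using \eqref{round} in the second. By Theorem~\ref{tutte}, $M_1$ has a minor on $X\cup R$ that preserves both restrictions and in which $R$ spans $X$.

In this minor, contract $t+1$ edges of a perfect matching of $R$, chosen to be skew to $X$. This creates $t+1$ vertices adjacent to all others. For each other vertex in turn, contract an edge that joins it to one of these and is not spanned by $X$. The resulting matroid is as required.
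\end{proof}

Call a set $Y$ \emph{linked} if any two distinct $b,b'\in Y$ are tied with some element $e_{bb'}$. Linked sets remain linked under contraction. The next two lemmas limit the dependencies in such a set.

\begin{lemma}\label{girth}
If $Y$ is linked in $M\in\cM$ and contains no circuit of size at most $5D+5$, then $Y$ has nullity at most $D+2$.
\end{lemma}
\begin{proof}
For $J\subseteq Y$, let $\wh J=J\cup\{e_{bb'}\colon b,b'\in J,\ b\ne b'\}$. We may assume that $E(M)=\wh Y$. If $J$ is a basis of $Y$, then $M|\wh J$ is a spanning $J$-clique, so Theorem~\ref{spanning} gives $N_0,\dots,N_D$.

Start again with $J=\varnothing$. Whenever some $N_{j-1}/\wh J$ and $N_j/\wh J$ differ on a subset of $\wh{J'}$, where $J'\subseteq Y$ and $|J'|\le5$, add $J'$ to $J$. Each $j$ is used at most once, so we end with $|J|\le5D$. Let $M'=M/\wh J$ and $N'=N_D/\wh J$. Any five elements of $Y-J$ are independent in $M'$, and hence in $N'$. Likewise $Y-J$ is linked in $N'$.

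We may assume that $Y$ is dependent. Choose $b\in Y-J$, let $Y'=Y-J-\{b\}$, and take supports in a frame of $N'$. By (F3), each element of $Y'$ is a loop or is parallel to a vertex in $N'/s(b)$. If $Y'$ had nullity at least two there, then so would some $X\subseteq Y'$ with $|X|\le4$. This would give $r_{N'}(X\cup\{b\})\le|X|-2+|s(b)|\le|X|$, a contradiction. So $r_{N'}(Y')\ge|Y'|-1$, and $r_{M'}(Y')\ge|Y'|-1-D$. As $J$ is independent, $r_M(Y)\ge|Y|-D-2$.
\end{proof}

\begin{lemma}\label{groups}
Let $Y$ be a linked set of nullity at most $k$ in $M\in\cM$. Any family of disjoint $(D+3)$-element sets $I\subseteq Y$ for which $Y-I$ spans $Y$ has at most $k(5D+5)$ members.
\end{lemma}
\begin{proof}
While $Y$ contains a circuit of size at most $5D+5$, contract it and remove it from $Y$. Each step lowers the nullity, so at most $k(5D+5)$ elements are removed. If some $I$ in the family is untouched, then the final nullity is at least $D+3$, contrary to Lemma~\ref{girth}.
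\end{proof}

\section{Charts}\label{charts}

Let $M$ be a limit with ground set $E$. A \emph{chart} of $M$ is a triple $(C,N,B)$, where $C\subseteq E$ is finite, $N$ is a finitary matroid on the disjoint union $E\cup B$ with frame $B$, and
\[r_N(X)=r_{M/C}(X)\quad\text{for all finite }X\subseteq E.\]
If an internal set spans an element of $E$ in $N$, then it does so in $M/C$. The converse may fail for infinite sets.

For $F\subseteq B$, let $E[F]=\{e\in E\colon s(e)\subseteq F\}$. Since $M$ is simple,
\begin{equation}\label{bounded}
|E[F]|\le h(|C|+|F|)\quad\text{for all finite }F.
\end{equation}
Let $G$ be the simple graph on $B$ whose edges are the two-element supports. Our first lemma lets us discard finitely many vertices.

\begin{lemma}\label{absorb}
For every finite $F\subseteq B$, there are finite sets $F'\subseteq B$ and $C'\subseteq E$ with $F\subseteq F'$ such that $(C\cup C',N/F',B-F')$ is a chart. The integer $|F'|-r_N(C')$ is nonnegative, is at most the number of components of $G$, and is zero if $E$ spans $N$.
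\end{lemma}
\begin{proof}
Let $F_0$ be a maximal subset of $F$ that is independent in $N/E$. It has at most one vertex in each component of $G$, and is empty if $E$ spans $N$. The matroid $N_1=N/F_0$ agrees with $N$ on $E$. For each $v\in F-F_0$, choose a circuit $Z_v\cup\{v\}$ of $N_1$ with $Z_v\subseteq E$, and let $V_v$ be the finite set of vertices spanned by $Z_v$ in $N_1$. By (F1), the support in $N_1$ of each element of $Z_v$ is inside $V_v$ or disjoint from it. A circuit cannot split into two nonempty skew parts, so all these supports lie in $V_v$. Hence $Z_v$ and $V_v$ have the same closure in $N_1$. Take $C'=\bigcup_v Z_v$ and $F'=F_0\cup\bigcup_v V_v$. Then $N/F'$ agrees with $N/C'$ on $E$, and $|F'|-r_N(C')=|F_0|$.
\end{proof}

We call this operation \emph{absorbing} $F$. It replaces $G$ by $G-F'$.

A limit $M$ of infinite rank $n$ is \emph{rich} if $|M|\ge\binom{n+1}{2}$, it is vertically $k$-connected for every finite $k$, and there is a constant $\epsilon>0$ such that each element is on at least $\epsilon n$ long lines.

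\begin{lemma}\label{exists}
Every rich limit has a chart.
\end{lemma}
\begin{proof}
By Theorem~\ref{clique}, $M$ has an $M(K_k)$-minor for every finite $k$. For each finite $X\subseteq E$, apply Lemma~\ref{link} to a suitable $M_i$, and then apply Theorem~\ref{spanning}. We obtain finite matroids $N_0^X,\dots,N_D^X$, each adjacent to the next, such that $N_0^X|X=M|X$ and $N_D^X$ has a frame.

Take an ultrafilter on the finite subsets of $E$ that contains $\{X\colon e\in X\}$ for each $e\in E$. Let $N_j$ be the finitary matroid with the same finite independent sets as the ultraproduct of the $N_j^X$. Its ground set contains $E$. The matroid $N_0$ agrees with $M$ on finite subsets of $E$, consecutive $N_j$ are adjacent, and the ultraproduct of the frames is a frame of $N_D$.

Choose a finite $C\subseteq E$ such that any two consecutive $N_j$ that differ on $E$ already differ on $C$. Then $N_0/C$ and $N_D/C$ agree on $E$. By (F2), $N_D/C$ has a frame $B$, which we make disjoint from $E$ by taking parallel copies. Restricting to $E\cup B$ gives a chart.
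\end{proof}

This chart has no connection with counting in the $M_i$, since it need not be internal. A chart is \emph{internal} if $B$ is identified with an internal set so that the relation $v\in s(e)$ is internal. It is \emph{$\delta$-dense}, for a constant $\delta>0$, if it is internal, $B$ is infinite, and $G$ has minimum degree at least $\delta|B|$. It is \emph{dense} if it is $\delta$-dense for some $\delta$. Absorption preserves density.

\begin{lemma}\label{dense}
Every rich limit has a dense chart.
\end{lemma}
\begin{proof}
Take a chart $(C,N,B)$, and delete any vertices that lie in no support. Write $x\sim y$ if $x$ and $y$ are distinct and lie on a long line of $M$. This relation is internal. Triangles of $M$ are tied in $N$, so (F3) has two consequences.
\begin{enumerate}[(i)]
\item If $x\sim y$ and $s(y)\ne\varnothing$, then $x$ has at most one vertex outside $s(y)$. If $y$ is an edge and $s(x)\ne\varnothing$, then $s(x)$ meets $s(y)$.
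\item If $v\in s(x)$ and $F\subseteq B$ is finite, then all but finitely many long lines through $x$ contain an edge joining $v$ to a vertex outside $F\cup s(x)$.
\end{enumerate}
For (ii), discard the finitely many lines that contain another element of $E[F\cup s(x)]$.

\begin{claim}\label{stars}
If $F\subseteq B$ is finite and an internal set $S\subseteq E$ contains no edge avoiding $F$, then $|S|=O(n)$.
\end{claim}
\begin{proof}[Proof of claim:]
We may assume that $S\cap E[F]=\varnothing$, so each $x\in S$ has exactly one vertex outside $F$. Let $k=h(|C|+|F|+2)$, and let $Y$ be the internal set of elements $y$ such that $x\sim y$ for at most $k$ elements $x\in S$. If $y$ is an edge avoiding $F$, then by (i) every such $x$ is in $E[F\cup s(y)]$, so $y\in Y$. By (ii), all but finitely many long lines through each $x\in S$ contain another element that lies in $Y$. Double counting gives $|S|\epsilon n/2\le k\alpha n^2$.
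\end{proof}

For an edge $e$, let $R(e)$ be the set of all $z$ such that $e\sim x\sim z$ for some $x\notin E[\varnothing]$. This set is internal, since $E[\varnothing]$ is finite.

\begin{claim}\label{balls}
There is a constant $\eta>0$ with $|R(e)|\ge\eta n^2$ for every edge $e$.
\end{claim}
\begin{proof}[Proof of claim:]
Let $k=h(|C|+4)$, and let $Y$ be the internal set of $z\in R(e)$ for which there are at most $k$ choices of $x$. If $z\in R(e)$ is an edge disjoint from $e$, then by (i) every choice lies in $E[s(e)\cup s(z)]$, so $z\in Y$. At least $\epsilon n/2$ elements $x\sim e$ lie outside $E[s(e)]$. Applying (ii) to a vertex of $x$ outside $s(e)$ shows that $x\sim z$ for at least $\epsilon n/2$ elements $z\in Y$. Thus $k|Y|\ge\epsilon^2n^2/4$.
\end{proof}

Call edges $e$ and $f$ \emph{close} if $|R(e)\cap R(f)|$ is not $O(n)$. By Claim~\ref{balls}, each edge is close to itself, and a set of edges with no close pair has size at most $\alpha/\eta$. So there is a finite set $Q$ of edges such that every edge is close to a member of $Q$. A \emph{walk} is a sequence $x_0\sim x_1\sim\dots\sim x_4$ with $x_0\in Q$ and no term in $E[\varnothing]$. The set of walks is internal.

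\begin{claim}\label{walks}
If $v\in B$, and $F\subseteq B$ is finite and disjoint from $s(Q)\cup\{v\}$, then there is a walk whose support contains $v$ and avoids $F$.
\end{claim}
\begin{proof}[Proof of claim:]
By (ii), some edge $f$ at $v$ avoids $F$. Let $e\in Q$ be close to $f$. By Claim~\ref{stars}, some edge $z\in R(e)\cap R(f)$ avoids $F\cup s(e)\cup s(f)$. This gives a walk $e\sim x\sim z\sim y\sim f$, whose support is $s(e)\cup s(z)\cup s(f)$ by (i).
\end{proof}

Absorb $s(Q)$ to obtain a chart $(C',N',B')$ with support function $s'$. We keep the same set of walks. By (i), each term of a walk $P$ adds at most one new vertex. So $P$ and $s'(P)$ have the same closure in $N'$, by (F1) and induction. For any finitely many walks we therefore have
\[|s'(P_1)\cup\dots\cup s'(P_k)|=r_{M/C'}(P_1\cup\dots\cup P_k).\]
By inclusion--exclusion, $|s'(P_1)\cap\dots\cap s'(P_k)|$ is an internal function of $(P_1,\dots,P_k)$ for each fixed $k$.

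Two applications of Claim~\ref{walks} show that each $v\in B'$ satisfies $\{v\}=s'(P_1)\cap s'(P_2)$ for some walks $P_1,P_2$. The pairs of walks that define a vertex in this way form an internal set. Whether two pairs define the same vertex is decided by a fourfold intersection. So we may identify $B'$ with an internal quotient set, and the relation $v\in s'(P)$ is then internal. By Claim~\ref{walks} again, $v\notin s'(x)$ if and only if there are walks $P_1,P_2$ with $v\notin s'(P_1)\cup s'(P_2)$ and $x\in\cl_{M/C'}(P_1\cup P_2)$. The new chart is thus internal.

Finally, (ii) holds in the new chart, so each vertex meets at least $\epsilon n/2$ edges. By \eqref{bounded}, its degree in the new graph is $\Omega(n)$. As $|E|\le\alpha n^2$, it follows that $|B'|=O(n)$, so the chart is dense.
\end{proof}

\section{Taming Charts}\label{taming}

The \emph{deficiency} of a dense chart is $d=|B|-r(M/C)$. It measures the infinite dependencies of $M/C$, which $N$ does not see. In this section we prove that it is finite. The limits here need not be rich.

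In a $\delta$-dense chart, $G$ has at most $1/\delta$ components. For each finite $F$, the graph $G-F$ has at most $2/\delta$ components, each infinite and of diameter at most $6/\delta$. In particular, its internal components are its ordinary components. A vertex $v$ is a \emph{root} if some element of $E$ has support $\{v\}$. A dense chart is \emph{robust} if $K-F$ is connected and contains a root for every component $K$ of $G$ and every finite $F$.

\begin{lemma}\label{robust}
One absorption turns a $\delta$-dense chart into a robust chart whose graph has at most $2/\delta$ components. This lowers the deficiency by an amount between $0$ and $1/\delta$.
\end{lemma}
\begin{proof}
Choose a finite $F$ maximising the number of components of $G-F$. No further finite deletion disconnects any of these components. Absorb $F$ together with one vertex from each of them. The infinitely many remaining neighbours of each such vertex become roots. The last assertion follows from Lemma~\ref{absorb}.
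\end{proof}

Consider a robust chart and a finite set $U\subseteq B$. For each $v\in B-U$, choose an element $t_v$, internally, as follows. If $v$ is a root, then $t_v$ has support $\{v\}$. Otherwise $t_v$ joins $v$ to a vertex that is nearer in $G-U$ to the set of roots; we call $v$ a \emph{child} of that vertex. The resulting forest has finite depth. So $T_U=\{t_v\colon v\in B-U\}$ is independent in $N$ and has the same closure there as $B-U$. In particular, $E[B-U]$ spans $B-U$ in $N$. Taking $U=\varnothing$ shows that $d\ge0$, and that further absorptions preserve $d$. They also preserve robustness.

A \emph{system} $\cP$ is a finite collection of vertex-disjoint finite trees in $G$, with an element of $E$ chosen for each tree edge. Write $U(\cP)$ for its vertices and $A(\cP)$ for the chosen elements. Call $\cP$ \emph{spare} if
\[A(\cP)\cup E[B-U(\cP)]\ \text{ spans }M/C.\]
The empty system is spare.

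Let $L(\cP)=A(\cP)\cup T_{U(\cP)}$, so that $|L(\cP)|=|B|-|\cP|$. Adding one vertex of each tree to $L(\cP)$ gives a basis of $N$. For each $P\in\cP$, choose an edge $b_P$ from $P$ to $B-U(\cP)$. If $\cI\subseteq\cP$, then the set
\begin{equation}\label{span}
L(\cP)\cup\{b_P\colon P\in\cP-\cI\}
\end{equation}
contains $A(\cI)$ and spans $B-U(\cI)$ in $N$. So it spans $M/C$ whenever $\cI$ is spare.

\begin{lemma}\label{spare}
If $\cP$ is a spare system in a robust chart and $|\cP|<d$, then there are infinitely many vertices $v$ such that adding the one-vertex tree $v$ to $\cP$ gives a spare system.
\end{lemma}
\begin{proof}
Let $U=U(\cP)$ and $A=A(\cP)$. Since $|L(\cP)|>r(M/C)$, the set $L(\cP)$ contains an internal circuit $Z$ of $M/C$. This circuit is infinite, because $L(\cP)$ is independent in $N$. As the forest has finite depth, there are infinitely many $v$ such that $t_v\in Z$ but $t_u\notin Z$ for each child $u$ of $v$. For such $v$, the set $A\cup E[B-U-\{v\}]$ contains $Z-\{t_v\}$, so it spans $t_v$ in $M/C$. Moreover $E[B-U-\{v\}]\cup\{t_v\}$ spans $B-U$ in $N$. Hence $A\cup E[B-U-\{v\}]$ spans $E[B-U]$ in $M/C$, and is spanning.
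\end{proof}

\begin{lemma}\label{finitecase}
If a robust chart has finite deficiency $d$ and its graph has $c$ components, then $d\le c(D+2)$.
\end{lemma}
\begin{proof}
Suppose that $d>c(D+2)$.

\begin{claim}
There is a system $\cP$ that is the disjoint union of $cd(5D+5)+1$ spare systems of size $d$, in which any two trees in the same component of $G$ are joined by an edge.
\end{claim}
\begin{proof}[Proof of claim:]
We add trees one at a time, completing each spare system before starting the next. Let $\cI$ be the current spare system, with $|\cI|<d$, and let $F$ be the set of all vertices used so far. By Lemma~\ref{spare}, choose $v\notin F$ such that $\cI\cup\{v\}$ is spare. Let $K$ be the component containing $v$. Choose a finite tree $P$ in $K-F-v$ that contains a neighbour of $v$ and a neighbour of each earlier tree in $K$. Let $P^+$ be obtained by attaching $v$ to $P$ with an edge $e$.

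Put $R=B-U(\cI)-V(P^+)$ and $X=A(\cI)\cup E(P)\cup E[R]$. Choose an edge $b$ from $P$ to $R$ and an edge $b'$ from $v$ to $R$. In $N$, the set $X\cup\{b\}$ spans $B-U(\cI)-\{v\}$. So it spans $M/C$, and $X$ has corank at most one in $M/C$. Also $X\cup\{e,b'\}$ spans $b$. Hence $X\cup\{e\}$ or $X\cup\{b'\}$ spans $M/C$. In the first case $\cI\cup\{P^+\}$ is spare, and in the second $\cI\cup\{P\}$ is spare.
\end{proof}

Let $M_1=M/(C\cup L(\cP))$ and $Y=\{b_P\colon P\in\cP\}$. We have $r(M_1)\ge|\cP|-d$, and $Y$ spans $M_1$, so $Y$ has nullity at most $d$. If an edge joins $P$ and $P'$, then it is tied with $b_P$ and $b_{P'}$ in $M_1$. By \eqref{span}, $Y$ remains spanning when the $d$ elements belonging to any one of our spare systems are removed.

Each of these systems has at least $D+3$ trees in one component. So some component $K$ serves in this way for more than $d(5D+5)$ of them. Contract the $b_P$ with $P$ outside $K$. What remains of $Y$ is a linked set of nullity at most $d$, which contradicts Lemma~\ref{groups} in a finite restriction.
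\end{proof}

\begin{lemma}\label{finite}
Every robust chart has finite deficiency.
\end{lemma}
\begin{proof}
Suppose that a $\delta$-dense robust chart has infinite deficiency. Order the vertices of a finite graph of minimum degree at least $\delta$ times its order uniformly at random. For $j\ge3$, Hoeffding's inequality for sampling without replacement \cite{hoeffding} shows that the first $j$ vertices induce minimum degree below $\delta j/2$ with probability at most $je^{-\delta^2(j-1)/8}$. These bounds are summable. So there are a finite $j_0$ and an internal ordering of $B$ whose initial segments $B_j$ induce minimum degree at least $\delta j/2$ for all $j\ge j_0$.

Let $\nu_j=j-r_{M/C}(E[B_j])$. Then $\nu_0=0$, $\nu_{j+1}\le\nu_j+1$, and $\nu_{|B|}$ is infinite. Fix a finite integer $k>j_0+2/\delta+4(D+2)/\delta$, and choose $j$ with $\nu_j=k$. Then $j\ge k>j_0$, so $G[B_j]$ has at most $2/\delta$ components. If $j$ were finite, a spanning forest of $G[B_j]$ would be independent in $M/C$, giving $\nu_j\le2/\delta$. So $j$ is infinite.

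Restriction now gives a $(\delta/2)$-dense chart of the limit $M|E[B_j]$, with deficiency $k$. By Lemma~\ref{robust}, this limit has a robust chart with at most $4/\delta$ components and with deficiency between $k-2/\delta$ and $k$. This contradicts Lemma~\ref{finitecase}.
\end{proof}

\section{Density and Minors}\label{density}

Fix a robust chart of a limit $M$ of rank $n$. By Lemma~\ref{finite}, the integer $\tau=n-|B|=r_M(C)-d$ is finite. The \emph{weight} $w(F)$ of a set $F$ of at most two vertices is the number of elements of $E$ with support exactly $F$. Weights are bounded, by \eqref{bounded}. Absorption does not change the weight of a remaining pair.

For trees $P\ne P'$ of a system, let $w(P)$ be the largest weight of a vertex of $P$. Let $w(P,P')$ be the largest weight of a pair with one vertex in each tree. The next lemma turns minors of $G$ into finite minors of $M$.

\begin{lemma}\label{minor}
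There is a set $F^*$ of $5d$ vertices such that every system $\cP$ containing each vertex of $F^*$ as a one-vertex tree satisfies
\[h(|\cP|+\tau)\ge w(\varnothing)+\sum_{P\in\cP}w(P)+\sum_{\{P,P'\}\subseteq\cP}w(P,P').\]
\end{lemma}
\begin{proof}
By Lemma~\ref{spare}, there are disjoint $d$-element sets $F_1,\dots,F_5\subseteq B$, each forming a spare system of one-vertex trees. Let $F^*$ be their union. We may assume that $C$ is independent. Let $L=L(\cP)$. For each $a$, the set $L\cup\{b_P\colon P\notin F_a\}$ spans $M/C$ by \eqref{span}, and has $|B|-d$ elements. Its union $\beta_a$ with $C$ is thus a basis of $M$. In particular $L$ is independent, and $r(M/L)=|\cP|+\tau$.

For each term on the right side of the inequality, choose a support attaining it. Let $X$ be the set of elements with these supports. It suffices to show that $(M/L)|X$ is simple. If not, then $M$ has an internal circuit $Z\subseteq L\cup\{x,y\}$ for some $x,y\in X$.

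Some $F_a$ avoids $s(x)\cup s(y)$. Then $x$ and $y$ are spanned by a finite subset $\beta'$ of $\beta_a$. As $\beta_a$ is a basis, $Z\subseteq\beta'\cup\{x,y\}$. So $Z$ is finite, and each of its elements is spanned in $N$ by the others.

Suppose that a tree $P$ meets the support of exactly one element of $Z\cap\{x,y\}$, say $x$. Then $E(P)\cup(B-V(P))$ spans $x$ in $N$. Since $x$ has just one vertex in $P$, this set spans all of $V(P)$. That is impossible, as $|E(P)|<|V(P)|$. So the elements of $Z\cap\{x,y\}$ meet the same trees, and by the choice of $X$ they have a common support $F$. This set lies in $U(\cP)$ and has at most one vertex in each tree, so $L$ is independent in $N/F$. But $Z$ meets $L$ because $M$ is simple, and an element of $Z\cap L$ is spanned by $F$ and the rest of $L$. This is a contradiction.
\end{proof}

A robust chart is \emph{uniform} if all pairs have the same weight $g$ and all vertices have the same weight $\sigma$. Both are then positive. The \emph{polynomial} of such a chart is
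\[\pi(x)=g\tbinom{x-\tau}{2}+\sigma(x-\tau)+w(\varnothing).\]
Thus $|M|=\pi(n)$. Applying Lemma~\ref{minor} to systems of one-vertex trees gives
\begin{equation}\label{lower}
h(m)\ge\pi(m)\quad\text{for all large finite }m.
\end{equation}

\begin{lemma}\label{uniform}
Every rich limit $M$ with $|M|=h(r(M))$ has a uniform chart.
\end{lemma}
\begin{proof}
Take a robust chart, using Lemmas~\ref{dense} and~\ref{robust}. After each absorption below, $B$, $\tau$ and $F^*$ refer to the new chart; $d$ does not change.

Let $g$ be the largest weight carried by infinitely many disjoint pairs. A maximal matching of heavier pairs is finite. After absorbing it, every pair has weight at most $g$. Call a pair \emph{full} if it has weight $g$.

Some component of $G$ contains infinitely many disjoint full pairs. For finite $m\ge5d$, choose $\binom{m-5d}{2}$ of them avoiding $F^*$, and view them as the edges of $K_{m-5d}$. By robustness, we can connect the ends belonging to each vertex of $K_{m-5d}$ in turn by a finite tree, avoiding $F^*$, the other ends, and the earlier trees. Lemma~\ref{minor} gives $h(m+\tau)\ge g\binom{m-5d}{2}$. This then holds for $m=|B|$ too, so $|M|\ge g\binom{|B|}{2}-O(n)$. Only $O(n)$ elements of $M$ are not edges. Hence only $O(n)$ pairs are not full.

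So only finitely many vertices are in more than $|B|/(20d+20)$ pairs that are not full. Absorb them. Now each vertex is in at most $|B|/(10d+10)$ such pairs. Thus $G$ is connected, and at least $|B|/3$ vertices form full pairs with every vertex of $F^*$. Among these there are arbitrarily large finite sets in which all pairs are full, since a random subset of fixed size fails with probability $O(1/n)$.

Let $\sigma$ be the largest weight carried by infinitely many vertices. Take such a set of $m-5d$ vertices, and join its members to vertices of weight $\sigma$ by disjoint finite paths avoiding $F^*$. Lemma~\ref{minor} gives
\[h(m+\tau)\ge g\tbinom m2-g\tbinom{5d}{2}+\sigma(m-5d)\]
for all finite $m\ge5d$, and hence for $m=|B|$. Since $|M|=h(|B|+\tau)$, we obtain
\[\sum_{\{u,v\}\subseteq B}\bigl(g-w(\{u,v\})\bigr)+\sum_{v\in B}\bigl(\sigma-w(\{v\})\bigr)\le O(1).\]
Only finitely many terms are negative, so only finitely many are nonzero. Absorb all vertices involved in nonzero terms, and let $F'$ be the set removed. Every remaining pair has weight $g$, and every remaining vertex has weight $\sigma+g|F'|$.
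\end{proof}

\section{The Main Result}\label{mainsec}

It remains to supply rich limits. Let $a=\limsup h(n)/n^2$, which is positive and finite, and let $f(n)=0.9an^2$. Call $n$ a \emph{record} if $h(n)-f(n)\ge h(m)-f(m)$ for all $m\le n$. There are infinitely many records, and $h-f$ tends to infinity along them. If $n\ge1$ is a record, then $h(n)>h(n-1)$, so there is an extremal matroid of rank $n$.

\begin{lemma}\label{records}
A limit of extremal matroids whose ranks are records tending to infinity is rich.
\end{lemma}
\begin{proof}
Let $M$ be extremal, with rank a record $n$. Then $|M|\ge\binom{n+1}{2}$. For each element $e$,
\[|M|-\elem(M/e)\ge h(n)-h(n-1)\ge0.9a(2n-1).\]
Lines have at most $h(2)$ points, so $e$ is on $\Omega(n)$ long lines.

Fix $k$. Suppose that $(X,Y)$ partitions $E(M)$ with $\lambda_M(X)\le k$ and $r(X)\le r(Y)=n-j<n$. Then $1\le j\le n/2$ and $r(X)\le j+k$. There is a constant $c$ with $h(m)\le1.1am^2+c$ for all $m$. Hence
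\begin{align*}
1.35ajn\le f(n)-f(n-j)&\le h(n)-h(n-j)\le|X|\\
&\le1.1a(j+k)^2+c\le1.1ajn+2.2ak^2+c.
\end{align*}
This is impossible when $n$ is large in terms of $k$.
\end{proof}

\begin{lemma}\label{poly}
There is a polynomial $\pi$ such that $h(n)=\pi(n)$ for all large $n$. Every limit of extremal matroids whose ranks tend to infinity is rich and has a uniform chart with polynomial $\pi$.
\end{lemma}
\begin{proof}
Take a limit as in Lemma~\ref{records}, of rank $n$. Let $\pi$ be the polynomial of a uniform chart given by Lemma~\ref{uniform}. Then $h(n)=\pi(n)$, and $\pi\le h$ eventually by \eqref{lower}. Any polynomial $\pi'$ that is eventually at most $h$ satisfies $\pi'(n)\le\pi(n)$ at the infinite integer $n$, and so is eventually at most $\pi$. Therefore $\pi$ does not depend on the limit or the chart.

If $h\ne\pi$ at infinitely many records, then a limit taken along those records gives a contradiction. So $h=\pi$ at all large records. The polynomial $\pi-f$ therefore tends to infinity, and is eventually increasing. For each large finite record $m$,
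\[h(m+1)-f(m+1)\ge\pi(m+1)-f(m+1)\ge\pi(m)-f(m)=h(m)-f(m),\]
so $m+1$ is a record. Thus all large integers are records, and the lemma follows.
\end{proof}

The exact value of $h$ now forces more structure.

\begin{lemma}\label{modular}
Let $M$ be a limit of extremal matroids whose ranks tend to infinity, with a uniform chart. Let $v\in B$ and $S_v=E-E[B-\{v\}]$. Then any two elements of $S_v$ form a triangle with an element of $E[B-\{v\}]$, and $S_v$ spans $M$.
\end{lemma}
\begin{proof}
Let $n=r(M)$ and $e\in S_v$. No two elements of $E[B-\{v\}]$ span $e$, so this set gives $\pi(n-1)$ distinct points of $M/e$. Since $h(n-1)=\pi(n-1)$, these are all the points of $M/e$. This proves the first assertion.

Let $F$ be a set of one or two vertices other than $v$. Choose $u\in F$ and an edge $e$ joining $u$ to $v$, and let $F'=(F-\{u\})\cup\{v\}$. Each $x$ with support $F'$ forms a triangle with $e$ and some $y\in E[B-\{v\}]$, and (F1) gives $s(y)=F$. The map $x\mapsto y$ is injective, because $E[F']$ does not span $e$. It is surjective, because $w(F')=w(F)$. So $S_v$ spans $E-E[\varnothing]$. As $E[\varnothing]$ is finite, vertical connectivity shows that $S_v$ spans $M$.
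\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{poly} gives the formula for $h$, where $g$ is the weight of a pair in a uniform chart. For (2), restrict the limit to $E[F]$ for an $m$-element set $F\subseteq B$. Let $T$ be a basis of $C$, and let $V$ consist of one element with support $\{v\}$ for each $v\in F$.

If (1) fails, take a limit $M$ of counterexamples whose ranks tend to infinity. Choose an internal basis $J\subseteq S_v$. For distinct $x,x'\in J$, let $y_{xx'}\in E[B-\{v\}]$ complete a triangle with them. For distinct $x,x',x''\in J$, the elements $y_{xx'},y_{x'x''},y_{xx''}$ lie in the plane spanned by $x,x',x''$ and do not span $x$. So they form a triangle. In the complete graph on $J\cup\{0\}$, label the edge $0x$ by $x$ and the edge $xx'$ by $y_{xx'}$. Every triangle of this graph is a triangle of $M$, so each edge is spanned by any internal path joining its ends. Thus cycles are dependent and spanning trees are bases. We have found an internal spanning clique, which contradicts the choice of $M$.
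\end{proof}

\section{Finite Fields and Geometries}

We first translate Lemma~\ref{modular} into linear algebra.

\begin{proof}[Proof of Theorem~\ref{field}]
Otherwise, take a limit $M$ of represented counterexamples whose ranks tend to infinity, with a uniform chart. It is represented in an internal $\bF$-vector space $V$, which it spans. Let $\bE$ be the set of scalar multiples of its vectors, and let $W$ be the span of $C$. For each $v\in B$, choose internally a vector $x_v\in\bE$ with support $\{v\}$. Any finitely many $x_v$ are independent modulo $W$, and an element with support $F$ lies in $W+\sum_{v\in F}\bF^*x_v$. Lemma~\ref{modular} gives the following rule.
\begin{itemize}
\item[$(*)$] If $y,y'\in\bE$ have the same nonzero coefficient of some $x_v$, then $y-y'\in\bE$.
\end{itemize}
The rule survives replacing each $x_v$ by any vector in $\bF^*x_v+W$. Fix $o\in B$, and replace the other $x_v$ so that $x_o-x_v\in\bE$. By $(*)$, we have $x_u-x_v\in\bE$ for all $u,v$.

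For $u\ne v$, let $H$ be the set of maps $\phi(y)=\gamma y+w$, with $\gamma\in\bF^*$ and $w\in W$, such that $x_u-\phi(x_v)\in\bE$. Then $|H|=g$. Applying $(*)$ with multiples of $x_u-x_{u'}$ and $x_v-x_{v'}$ shows that $H$ does not depend on $u$ and $v$. If $\phi,\phi'\in H$ and $u,v,v'$ are distinct, then
\[x_u-\phi(\phi'(x_{v'}))=(x_u-\phi(x_v))+\gamma(x_v-\phi'(x_{v'}))\in\bE.\]
So $H$ is a group. Let $\Gamma$ be its group of linear parts and $\Lambda\subseteq W$ its group of translations. Then $\Gamma\Lambda=\Lambda$ and $|\Gamma||\Lambda|=g$.

If $\Gamma$ is nontrivial, choose $\phi\in H$ whose linear part $\gamma$ generates $\Gamma$, and subtract the fixed point of $\phi$ from every $x_v$. The map $y\mapsto\gamma y$ then belongs to $H$. Applying $(*)$ to $x_u-x_o$ and $x_u-\gamma x_o$ gives $x_o\in\bE$. So, whether or not $\Gamma$ is trivial, we may assume that $x_o\in\bE$ and that $H$ consists of all maps $y\mapsto\gamma y+\lambda$ with $\gamma\in\Gamma$ and $\lambda\in\Lambda$.

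Let $\Omega$ be the set of vectors $y$ with no $x_o$-term such that $x_o-y\in\bE$. It consists of the $\phi(x_v)$ with $\phi\in H$ and $v\ne o$, together with a subset of $W$ containing $0$. In particular it is internal. For $y\in\Omega\cap W$ and $v\ne o$, rule $(*)$ gives $x_v-y\in\bE$, and then
\[x_o-\phi(y)=(x_o-\phi(x_v))+\gamma(x_v-y)\in\bE\]
for each $\phi\in H$ with linear part $\gamma$. So $\Omega$ is $H$-invariant and contains $\Lambda$. Also $\Omega-\Omega\subseteq\bE$ by $(*)$.

It follows that $\lambda$, $y+\lambda$ and $y-\gamma y'+\lambda$ lie in $\bE$ for all $\lambda\in\Lambda$, $\gamma\in\Gamma$ and distinct $y,y'\in\Omega\cup\{x_o\}$. By Lemma~\ref{modular}, $\Omega\cup\{x_o\}$ spans $V$ internally. Choose an internal subset of it that is a basis modulo the span of $\Lambda$. This exhibits a spanning $\DG(r(M),\Gamma,\Lambda)$, a contradiction.
\end{proof}

For the remainder, let $\bF$, $p$, $t$, $\Gamma$ and $N$ be as in Theorem~\ref{geom}, and let $\bF_p$ be the prime subfield. The next two lemmas adapt the constructions in \cite[Section 3]{nw}. Note that $\PG(t+2,2)$ is a minor of $\AG(t+3,2)$, and $\AG(t+1,p)$ is a restriction of $\PG(t+1,p)$.

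\begin{lemma}\label{nominor}
The matroid $\DG(n,\Gamma)^t$ has no $N$-minor.
\end{lemma}
\begin{proof}
A \emph{$\Gamma$-frame matrix} is one whose nonzero columns have the form $b_i$ or $\gamma b_j-b_i$ with $\gamma\in\Gamma$. The matroids represented by such a matrix with at most $t$ arbitrary rows appended form a minor-closed class \cite[Lemma 3.1]{nw}. Suppose that a geometry of rank $t+r$ is in this class. Choose $r$ columns that stay independent when the appended rows are removed. Removing these rows is injective on their span. So the rank-$r$ flat that they span is represented by a $\Gamma$-frame matrix, and is a restriction of $\DG(r,\Gamma)^0$. We rule this out in each case.

In case (c), the flat is a line with $p+1$ or $p$ points. This exceeds $|\Gamma|+2=(p+3)/2$. In case (a), we may take the flat to be the Fano plane. It would be covered by the three coordinate lines, but any three lines covering the Fano plane are concurrent.

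In case (b), the flat is $\AG(2,3)$, and the coordinate lines partition it into three triples. These have the forms $b_1-A_1b_2$, $b_2-A_2b_3$ and $b_1-A_3b_3$, for three-element sets $A_i\subseteq\bF^*$. As every line of $\AG(2,3)$ has three points, $A_1A_2=A_3$. So $A_1$ is invariant under the ratios of elements of $A_2$, which must generate a subgroup of order three. There is no such subgroup in characteristic three.
\end{proof}

\begin{lemma}\label{hasminor}
For large $n$, each of the following has an $N$-minor:
\begin{enumerate}[(i)]
\item $\DG(n,\Gamma',\Lambda)$, for fixed $\Gamma'$ and $\Lambda$ whose span has dimension greater than $t$;
\item $\DG(n,\bF^*)^t$, in case (c);
\item any matroid obtained by adding a new point of $\bF^n$ to $\DG(n,\Gamma)^t$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $\Lambda_0\subseteq\Lambda$ be the $\bF_p$-span of $t+1$ independent vectors. In the three cases respectively, the sets
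\begin{gather*}
\{b_1,b_2\}+\{b_3,b_4\}+\Lambda_0,\qquad \{b_1-b_2,\,b_2-b_3,\,b_3-b_1\}+\Lambda_0,\\
\{0,b_1\}+\Lambda_0
\end{gather*}
give $\AG(t+3,2)$, $\AG(t+2,3)$ and $\PG(t+1,p)$. For (ii), note that $\DG(t+2,\bF^*)^t\cong\PG(t+1,p)$.

For (iii), let $w=\lambda+\sum w_ib_i$ span the new point. Either at least three $w_i$ are nonzero, or exactly two are and $-w_i/w_j\notin\Gamma$ for these two. Keep three nonzero coordinates, or two in the latter case. Contracting some $b_i$ or $b_i-\gamma b_j$ turns $\DG(n,\Gamma)^t$ into $\DG(n-1,\Gamma)^t$, up to simplification. Among the other coordinates, find two disjoint groups of $p$ on each of which $w$ is constant. Merge each group by contracting vectors $b_i-b_j$, and contract the remaining $b_i$ that were not kept. We are left with the kept coordinates and two more, $b_4$ and $b_5$, on which $w$ vanishes. Adding a multiple of $\lambda$ to a kept $b_i$ preserves the geometry, so we may assume that $\lambda=0$.

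In cases (a) and (b), rescale so that $w=b_1+b_2+b_3$, and contract $w$. Then
\[\{0,b_1,b_2,b_3\}+\{b_4,b_5\}+\bF_2^t\qquad\text{and}\qquad\{b_1,b_2,b_3\}+\bF_3b_4+\bF_3^t\]
give $\AG(t+3,2)$ and $\AG(t+2,3)$ respectively.

In case (c), we reduce to $w=b_1-xb_2$ with $x\notin\Gamma$. If some ratio $-w_i/w_j$ of kept coordinates is outside $\Gamma$, contract the third kept coordinate, if there is one. Otherwise the product of three such ratios shows that $-1\in\Gamma$. Scaling $w$, and scaling coordinates by elements of $\Gamma$, we may then assume that $w=b_1+b_2+b_3$. Let $\gamma+1$ be the least quadratic nonresidue and contract $b_3-\gamma b_2$. This gives $x=-(\gamma+1)\notin\Gamma$.

Now contract $w$. Since $\Gamma\cup x\Gamma=\bF^*$, every point in the span of $b_2$, $b_4$ and $\bF^t$ is present. These points form $\PG(t+1,p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
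By Lemma~\ref{nominor}, $h_{\cM}(n)\ge f_{q,|\Gamma|,t}(n)$ for $n\ge t$. The class omits a line and contains no projective plane of characteristic other than $p$. It also omits the $\GF(p)$-representable matroid $N$. So it is quadratic by Theorem~\ref{grt}, and $g\ge q^t|\Gamma|$.

Let $M$ be extremal of large rank $n$. By Theorem~\ref{field}, a representation of $M$ contains $\DG(n,\Gamma',\Lambda)$ with $|\Gamma'||\Lambda|=g$. By Lemma~\ref{hasminor}(i), the span of $\Lambda$ has dimension at most $t$. The dimension is exactly $t$, since otherwise $g<q^t$. In cases (a) and (b), the bound on $g$ forces $\Lambda=\bF^t$ and $\Gamma'=\bF^*$. In case (c), we have $\Lambda=\bF^t$ and $|\Gamma'|\ge(p-1)/2$, so $\Gamma'=\Gamma$ by Lemma~\ref{hasminor}(ii). Thus $M$ contains $\DG(n,\Gamma)^t$, and by Lemma~\ref{hasminor}(iii) it has no other points.
\end{proof}

\end{document}
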